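\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\vt}{{\vec t}}
\newcommand{\vs}{{\vec s}}
\newcommand{\valpha}{{\vec\alpha}}
\newcommand{\vepsilon}{{\vec\epsilon}}
\newcommand{\veta}{{\vec\eta}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\uap}{UAP}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
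\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{inverse}{Inverse Theorem
(Candela, Gonz\'alez-S\'anchez, and Szegedy~\cite{CGS})}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Uniform compactness of dual functions]
{Uniform compactness of the dual functions of Gowers norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inverse theorem for the Gowers norms describes dual functions up
to an error that is small in the mean. We study them up to an error
that is small at every point. On any abelian group of order $N$, we
show that the unit ball of the Fourier algebra of order $d$ of Host
and Kra lies within uniform distance $\delta$ of the convex hull of
$\exp(\delta^{-C}(\log N)^{d-1})$ functions bounded by $\delta^{-C}$,
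where $C$ depends only on $d$. The exponent $d-1$ is optimal, and the
proof uses no inverse theorem beyond Fourier analysis. We deduce a
bound for the entropy of the Gowers norms that is polynomial in
$1/\delta$, an Alon--Roichman theorem of every order, and a form of
the inverse theorem on random sets of polylogarithmic size. We also
answer a question of Host and Kra: for $d\geq3$, their algebra norm is
not equivalent to Tao's uniform almost periodicity norm.
\end{abstract}

\maketitle

\section{Introduction}

The uniformity norms $U(d)$ entered additive combinatorics with
Gowers's proof of Szemer\'edi's Theorem~\cite{gowers}. The obstructions
to their being small can be described in two ways. The first is by the
\emph{dual functions} of Green and Tao~\cite{GT}, which are averages
over cubes with one prescribed vertex. They are easy to define, but
each one is built from arbitrary functions, and so they appear to form
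a very large class. The second is algebraic. It was obtained for
the integers by Green, Tao, and Ziegler~\cite{GTZ}, for vector spaces
in~\cite{BTZ,TZ}, and recently in general:

\begin{inverse}
For $d\geq2$ and $\delta>0$, there exist a finite family of filtered
nilmanifolds of degree at most $d-1$ and constants $L,\kappa>0$ with the
following property. For a finite abelian group $Z$, let
$\CN(d,\delta)$ be the class of functions $F\circ p$, where $p$ is a
polynomial map from $Z$ to one of these nilmanifolds, $|F|\leq1$, and
$F$ has Lipschitz norm at most $L$. If $|f|\leq1$ and
$\norm f_{U(d)}\geq\delta$, then $|\E_{x\in Z}f(x)\phi(x)|\geq\kappa$
for some $\phi\in\CN(d,\delta)$.
\end{inverse}

Host and Kra~\cite{HK} proposed to study the dual functions directly,
by the methods of harmonic analysis. They formed from them a Banach
algebra $A(d)$, the Fourier algebra of order $d$, which is the
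classical Fourier algebra when $d=2$. Their main theorem is a
compactness statement for dual functions, with an error in $L^2$ and
with bounds coming from a regularity lemma. They also observed that
the Inverse Theorem amounts to approximating dual functions, with an
error in $L^1$, by combinations of nilsequences.

An error in the mean gives no information on a sparse set, and the
natural norm for approximation in a Fourier algebra is the uniform one.
For the similar functions obtained by averaging over arithmetic
progressions with a prescribed difference, uniform approximation is
known to go wrong. Bri\"et and Labib~\cite{BL} used locally decodable
codes to show that these functions can be too numerous to be uniformly
approximated by polynomial phases of the expected degree, and Bri\"et
and Green~\cite{BrG} obtained a counterexample in the integers.

We show that cubes behave differently. On an arbitrary abelian group of
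order $N$, every function in the unit ball of $A(d)$ is uniformly
within $\delta$ of a combination, with coefficients of total size
$\delta^{-C}$, of functions from one fixed family of cardinality at most
$$
 \exp\bigl(\delta^{-C}(\log N)^{d-1}\bigr)
$$
(Theorem~\ref{th:main}). Up to the factor $\delta^{-C}$, the exponent is
the one obtained by counting polynomials of degree $d-1$ on $\F_2^n$,
and the power of $\log N$ cannot be lowered. It follows that the unit
ball has metric entropy at most $\delta^{-C}(\log N)^d$ in the uniform
norm, and that $\delta^{-C}(\log N)^{d-1}$ random points suffice to
integrate all of its elements simultaneously. For $d=2$, the latter is
the abelian case of the theorem of Alon and Roichman~\cite{AR}. We also
transfer the Inverse Theorem to random sets of this size
(Section~\ref{subsec:random}).

The closest earlier result known to us is that of Bhattacharyya and
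Gopi~\cite{BG}. Using the inverse theorem over a fixed finite field
$\F$, they showed that the bounded functions on $\F^n$ admit a
$\delta$-net of cardinality $\exp(O_{\delta,\F,d}(n^{d-1}))$ for the norm
$U(d)$. Corollary~\ref{cor:gowers} extends this to all finite abelian
groups, with polynomial dependence on $\delta$. By comparison,
polynomial bounds in the inverse theorem have been obtained over finite
fields for $d=3$~\cite{GGMT} and $d=4$~\cite{GP}, and quasipolynomial
bounds for the integers~\cite{LSS}, for vector spaces of large
characteristic~\cite{M2}, and for general groups when $d=4$~\cite{M1}.
Those theorems identify the obstructions algebraically, which ours does
not. On the other hand, they control dual functions only in the mean.

The proof is a short induction on $d$. Once the vertex opposite to the
prescribed one is fixed, the other vertices of a cube fall into
antipodal pairs. Each pair affects the dual function only through the
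matrix coefficients of a family of contractions, and this family is
small by the inductive hypothesis. A known principle from the learning
theory of quantum states~\cite{A,ACHKN} says that such coefficients can
be described with very few bits.

Finally, Host and Kra asked whether the norm of $A(d)$ equals the
uniform almost periodicity norm $\uap^{d-1}$ of Tao~\cite{T}. Using the
exact exponent in Theorem~\ref{th:main}, we show that for every
$d\geq3$ the two norms are not even equivalent uniformly in the group
(Theorem~\ref{th:uap}).

\section{Dual functions: definitions and elementary bounds}

\subsection{Notation}
The letter $Z$ always denotes an abelian group of finite order
$N\geq2$, and $\E$ denotes a uniform average. Functions are complex
valued, the norms $\norm\cdot_p$ refer to the uniform probability
measure, and $\langle f;g\rangle=\E_{x\in Z}f(x)g(x)$. For a family
$\CF$ of functions, $\co(\CF)$ is the set of finite sums
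$\sum c_i\psi_i$ with $\psi_i\in\CF$ and $\sum|c_i|\leq1$.

We take $d\geq2$ and $0<\delta\leq1/2$. The letters $C$ and $c$ stand for
positive constants that depend only on $d$ and may change from line to
line. In particular, such constants can be absorbed in $\delta^{-C}$.

As in~\cite{HK}, we write $V_d=\{0,1\}^d$,
$\wt V_d=V_d\setminus\{\vec0\}$, and
$\vepsilon\cdot\vt=\sum\epsilon_it_i$ for $\vepsilon\in V_d$ and
$\vt\in Z^d$. For $\veta\in V_{d-1}$, the vertices $\veta0,\veta1\in V_d$
are obtained by appending a digit, and $\veta^{\,*}$ is obtained by
changing every digit of $\veta$.

We use Hoeffding's Inequality in the following form. If
$X_1,\dots,X_k$ are independent copies of a complex random variable $X$
with $|X|\leq1$, then
\begin{equation}
\label{eq:hoeffding}
 \mathbb P\Bigl(\Bigl|\frac1k\sum_{j=1}^kX_j-\E X\Bigr|>u\Bigr)
 \leq4e^{-ku^2/4}.
\end{equation}

\subsection{The uniformity norms and the Fourier algebras}
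The \emph{cubic convolution product} of functions $f_\vepsilon$,
$\vepsilon\in\wt V_d$, is
$$
 \CD_d(f_\vepsilon)(x)=\E_{\vt\in Z^d}
 \prod_{\vepsilon\in\wt V_d}f_\vepsilon(x+\vepsilon\cdot\vt).
$$
The \emph{dual function} $\CD_df$ is obtained by taking
$f_\vepsilon=f$ when $\sum\epsilon_i$ is even and $f_\vepsilon=\bar f$
otherwise. The Gowers norm is given by
$\norm f_{U(d)}^{2^d}=\langle f;\CD_df\rangle$.

\begin{definition}[Host and Kra~\cite{HK}]
The norm $\norm g_{A(d)}$ is the infimum of
$$
 \sum_j\prod_{\vepsilon\in\wt V_d}\norm{f_{j,\vepsilon}}_{2^{d-1}}
$$
over all representations $g=\sum_j\CD_d(f_{j,\vepsilon})$. We let $B(d)$
denote its unit ball.
\end{definition}

Since $Z$ is finite, $B(d)$ is the convex hull of the compact set of
products $\CD_d(f_\vepsilon)$ with all
$\norm{f_\vepsilon}_{2^{d-1}}\leq1$. Only real functions are used
in~\cite{HK}. Allowing complex ones can only decrease the norm, and so
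our results apply to that convention too.

\subsection{Elementary bounds}
Both of the following estimates are variants of standard ones. The first
implies that $\norm g_\infty\leq\norm g_{A(d)}$.

\begin{lemma}
\label{lem:holder}
For every $\valpha\in\wt V_d$,
$$
 \norm{\CD_d(f_\vepsilon)}_\infty\leq\norm{f_\valpha}_1
 \prod_{\vepsilon\in\wt V_d\setminus\{\valpha\}}
 \norm{f_\vepsilon}_{2^{d-1}}.
$$
\end{lemma}

\begin{proof}
We can assume that the functions are nonnegative. Choose $j$ with
$\alpha_j=1$, and use the variables $s_j=\valpha\cdot\vt$ and $s_i=t_i$
for $i\neq j$. Then
$$
 \vepsilon\cdot\vt=\epsilon_js_j+
 \sum_{i\neq j}(\epsilon_i-\alpha_i\epsilon_j)s_i .
$$
Each variable $s_i$ with $i\neq j$ occurs in $2^{d-1}$ of these forms,
always with coefficient $\pm1$. The only form with
$\vepsilon\neq\vec0$ that involves none of these variables is
$\valpha\cdot\vt$. Average over them one at a time. At each step,
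H\"older's Inequality replaces the remaining factors that involve the
current variable, of which there are at most $2^{d-1}$, by their
$L^{2^{d-1}}$ norms. The last average is
$\E_{s_j}f_\valpha(x+s_j)=\norm{f_\valpha}_1$.
\end{proof}

\begin{lemma}
\label{lem:cs}
Let $m\geq2$ and $\valpha\in\wt V_m$. Let $G_\veta$, $\veta\in\wt V_m$, be
functions on $Z$ with $|G_\veta|\leq1$ for $\veta\neq\valpha$. Then
$$
 \Bigl|\E_{\vt\in Z^m}\prod_{\veta\in\wt V_m}G_\veta(\veta\cdot\vt)\Bigr|
 \leq\norm{G_\valpha}_{U(m)}.
$$
\end{lemma}

\begin{proof}
Choose $j$ with $\alpha_j=1$. Let $(e_i)$ be the standard basis of
$\Z^m$, and set $v_i=e_i$ if $\alpha_i=1$ and $v_i=e_j-e_i$ if
$\alpha_i=0$. The $v_i$ form a basis of $\Z^m$, and $\valpha\cdot v_i=1$
for all $i$.

If $\veta\neq\valpha$, then $\veta\cdot v_i=0$ for some $i$. Indeed,
either some $i$ has $\alpha_i=1$ and $\eta_i=0$, or else $\eta_j=1$ and
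some $i$ has $\alpha_i=0$ and $\eta_i=1$. After the substitution
$\vt=\sum s_iv_i$, the average therefore takes the form
$$
 \E_{\vs\in Z^m}\,G_\valpha(s_1+\dots+s_m)\prod_{i=1}^mb_i(\vs),
$$
where $|b_i|\leq1$ and $b_i$ does not depend on $s_i$. Applying the
Cauchy-Schwarz Inequality once for each variable removes the $b_i$, and
bounds the $2^m$-th power of the modulus by
$\norm{G_\valpha}_{U(m)}^{2^m}$.
\end{proof}

\subsection{Pinned convolutions}
The induction is carried out on averages over cubes with two prescribed
opposite vertices.

\begin{definition}
A \emph{pinned convolution of order $d$} is a function
\begin{equation}
\label{eq:pinned}
 \psi(x)=\E_{\vt\in Z^{d-1}}\prod_{\veta\in\wt V_{d-1}}
 a_\veta(\veta\cdot\vt)\,b_\veta(x-\veta\cdot\vt),
\end{equation}
where $|a_\veta|\leq1$ and $|b_\veta|\leq1$. The set of these functions is
denoted by $\CP(d)$.
\end{definition}

\begin{lemma}
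\label{lem:pinned}
\begin{enumerate}
\item If all $|f_\vepsilon|\leq1$, then
$\CD_d(f_\vepsilon)\in\co(\CP(d))$.
\item If $\psi\in\CP(d)$, then $|\psi|\leq1$ and
$|\langle f;\psi\rangle|\leq\norm f_{U(d)}$ for every $f$.
\item If $|f|\leq1$, then
$\norm f_{U(d)}^{2^d}\leq\sup_{\psi\in\CP(d)}|\langle f;\psi\rangle|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the definition of $\CD_d(f_\vepsilon)(x)$, substitute $t_i=-s_i$ for
$i<d$ and $t_d=u-x+s_1+\dots+s_{d-1}$. The argument of $f_{\veta0}$
becomes $x-\veta\cdot\vs$, and that of $f_{\veta^{\,*}1}$ becomes
$u+\veta\cdot\vs$. Thus
$$
 \CD_d(f_\vepsilon)=\E_{u\in Z}\,f_{1\cdots1}(u)\,\psi_u,
$$
where $\psi_u$ is given by~\eqref{eq:pinned} with
$a_\veta=f_{\veta^{\,*}1}(u+\cdot)$ and $b_\veta=f_{\veta0}$. This
proves~(1), and~(3) follows by applying~(1) to $\CD_df$.

For~(2), write $x=t_1+\dots+t_d$ in $\langle f;\psi\rangle$. The arguments
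of $a_\veta$, $b_\veta$, and $f$ are then the forms indexed by
$\veta0$, $\veta^{\,*}1$, and $1\cdots1$. Each element of $\wt V_d$
occurs once, and Lemma~\ref{lem:cs} applies with $m=d$.
\end{proof}

\section{A result of uniform approximation}

\subsection{The approximation theorem}
We can now state our main theorem.

\begin{theorem}
\label{th:main}
For every $d\geq2$ there exists $C=C(d)$ with the following property.
For every abelian group $Z$ of order $N\geq2$ and every
$0<\delta\leq1/2$, there is a family $\CF\subset\CP(d)$ with
$$
 \log|\CF|\leq\delta^{-C}(\log N)^{d-1}
$$
such that every function $g$ with $\norm g_{A(d)}\leq1$ has a
decomposition $g=h+r$ with
$$
 h\in\delta^{-C}\co(\CF)\quad\text{and}\quad\norm r_\infty\leq\delta.
$$
If $g$ is a cubic convolution product of functions bounded by $1$, then
we can take $h\in\co(\CF)$.
\end{theorem}

\begin{remark}
Since the error is uniform, the theorem says something about functions
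that are arbitrarily sparse. If $\norm f_1\leq1$ and
$|\langle f;g\rangle|\geq2\delta$ for some $g\in B(d)$, then
$|\langle f;\psi\rangle|\geq\delta^{C+1}$ for some $\psi\in\CF$. No bound
on $\norm f_\infty$ and no pseudorandom majorant is needed.
\end{remark}

\begin{remark}
The exponent $d-1$ cannot be lowered, even if $\CF$ is allowed to be any
family of functions bounded by $1$. See Section~\ref{subsec:sharp}.
\end{remark}

\subsection{Matrix coefficients}
The main tool is a covering form of the mistake bound of Aaronson, Chen,
Hazan, Kale, and Nayak~\cite{ACHKN}. Its point is that the dimension $N$
enters only through its logarithm.

\begin{lemma}
\label{lem:matrix}
Let $\CT$ be a nonempty finite set of linear contractions of $L^2(Z)$,
and let $0<\gamma\leq1$. The pairs $(a,b)$ with $\norm a_2\leq1$ and
$\norm b_2\leq1$ can be divided into $M$ classes, with
$$
 \log M\leq108\,\gamma^{-2}\log N\,\log(5|\CT|),
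$$
in such a way that
$$
 |\langle a;Tb\rangle-\langle a';Tb'\rangle|\leq\gamma
 \quad\text{for all }T\in\CT
$$
whenever $(a,b)$ and $(a',b')$ lie in the same class.
\end{lemma}

A proof is given in Appendix~\ref{app:matrix}.

\subsection{Approximation of pinned convolutions}

\begin{proposition}
\label{prop:net}
There is a family $\CF\subset\CP(d)$ with
$\log|\CF|\leq\delta^{-C}(\log N)^{d-1}$ such that every element of
$\CP(d)$ is within uniform distance $\delta$ of $\co(\CF)$. For $d\geq3$,
every element of $\CP(d)$ is within uniform distance $\delta$ of $\CF$
itself.
\end{proposition}

\begin{proof}
For $d=2$, let $\CF$ be the set of characters. A character $\chi$ equals
$\chi*\chi$ and so lies in $\CP(2)$. If $|a|,|b|\leq1$, then
$\sum_\chi|\wh a(\chi)\wh b(\chi)|\leq1$, and so $a*b\in\co(\CF)$.

Now let $d\geq3$, and assume the result for $m=d-1$. Set
$$
 \sigma=2^{-d}\delta,\qquad\gamma=\tfrac12\,\sigma^{2^m}.
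$$
Note that $\gamma\geq\delta^C$.

\medskip\noindent\textbf{a) Testing the norm $U(m)$.}
Let $\CG\subset\CP(m)$ be the family given by the inductive hypothesis
with accuracy $\gamma$. Then
$\log|\CG|\leq\delta^{-C}(\log N)^{m-1}$. By part~(3) of
Lemma~\ref{lem:pinned}, every function $G$ with $|G|\leq1$ satisfies
\begin{equation}
\label{eq:test}
 \norm G_{U(m)}^{2^m}\leq\gamma+\max_{\phi\in\CG}|\langle G;\phi\rangle|.
\end{equation}

\medskip\noindent\textbf{b) Classifying pairs.}
For functions $a,b$ and $x\in Z$, write
$$
 [a,b]_x(y)=a(y)\,b(x-y).
$$
For $x\in Z$ and $\phi\in\CG$, define the operator
$T_{x,\phi}b(y)=\phi(y)b(x-y)$. It is a contraction of $L^2(Z)$, and
$$
 \langle a;T_{x,\phi}b\rangle=\langle[a,b]_x;\phi\rangle.
$$
Apply Lemma~\ref{lem:matrix} with accuracy $\gamma$ to these operators.
There are at most $N|\CG|$ of them, and $m\geq2$, so the number $M$ of
classes satisfies
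$$
 \log M\leq108\,\gamma^{-2}\log N\,\log(5N|\CG|)
 \leq\delta^{-C}(\log N)^m.
$$

Suppose that $a,b,a',b'$ are bounded by $1$ and that $(a,b)$ and $(a',b')$
are in the same class. For any $x$, the function
$G=\frac12([a,b]_x-[a',b']_x)$ is bounded by $1$, and
$|\langle G;\phi\rangle|\leq\gamma/2$ for all $\phi\in\CG$.
By~\eqref{eq:test}, $\norm G_{U(m)}^{2^m}\leq2\gamma=\sigma^{2^m}$. Thus
\begin{equation}
\label{eq:close}
 \bigl\lVert[a,b]_x-[a',b']_x\bigr\rVert_{U(m)}\leq2\sigma
 \quad\text{for every }x\in Z.
\end{equation}

\medskip\noindent\textbf{c) Conclusion.}
Formula~\eqref{eq:pinned} can be written
$$
 \psi(x)=\E_{\vt\in Z^m}\prod_{\veta\in\wt V_m}
 [a_\veta,b_\veta]_x(\veta\cdot\vt).
$$
Let $\psi'$ be defined in the same way from functions $a'_\veta,b'_\veta$
bounded by $1$. Assume that $(a_\veta,b_\veta)$ and $(a'_\veta,b'_\veta)$
are in the same class for each $\veta$. Fix $x$, and pass from $\psi(x)$
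to $\psi'(x)$ by changing one factor at a time. By Lemma~\ref{lem:cs}
and~\eqref{eq:close}, each change costs at most $2\sigma$. Hence
$$
 \norm{\psi-\psi'}_\infty\leq(2^m-1)\,2\sigma\leq\delta.
$$
For each of the at most $M^{2^m-1}$ lists of classes that can be realized
by functions bounded by $1$, choose one realization and place the
corresponding pinned convolution in $\CF$. This family has the required
properties.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Set $K=2^{d+1}/\delta$, and let $\CF$ be given by
Proposition~\ref{prop:net} with accuracy $\frac12\delta K^{1-2^d}$. This
accuracy is at least $\delta^C$, and so $\CF$ has the stated size. The
last assertion of the theorem follows from part~(1) of
Lemma~\ref{lem:pinned}.

For the general case, by convexity we can assume that
$g=\CD_d(f_\vepsilon)$ with all $\norm{f_\vepsilon}_{2^{d-1}}\leq1$. Let
$f'_\vepsilon$ be equal to $f_\vepsilon$ where $|f_\vepsilon|\leq K$ and to
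$0$ elsewhere. Then
$$
 \norm{f_\vepsilon-f'_\vepsilon}_1\leq K^{1-2^{d-1}}\leq1/K .
$$
Changing one function at a time and using Lemma~\ref{lem:holder}, we
obtain
$$
 \norm{g-\CD_d(f'_\vepsilon)}_\infty\leq2^d/K=\delta/2.
$$
By Lemma~\ref{lem:pinned}, $\CD_d(f'_\vepsilon)$ belongs to
$K^{2^d-1}\co(\CP(d))$. It is therefore within uniform distance
$\delta/2$ of $K^{2^d-1}\co(\CF)$. As $K^{2^d-1}\leq\delta^{-C}$, the proof
is complete. \qed

\section{Applications}

\subsection{Entropy and sampling}

\begin{corollary}
\label{cor:cover}
The set $B(d)$ can be covered by $\exp(\delta^{-C}(\log N)^d)$ balls of
radius $\delta$ for the uniform norm.
\end{corollary}

\begin{proof}
We use Maurey's empirical method~\cite{P}. By Theorem~\ref{th:main}, every
$g\in B(d)$ is within $\delta/2$ of some $h\in K\co(\CF)$, where
$K\leq\delta^{-C}$. Let $\CF'$ consist of $0$ and the functions
$\theta\psi$ with $\psi\in\CF$ and $\theta^4=1$. Then $h/2K$ is the
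expectation of a random element of $\CF'$.

Apply~\eqref{eq:hoeffding} at each point of $Z$, with $u=\delta/4K$ and
with $k$ the least integer larger than $4u^{-2}\log(4N)$. It shows that
$h/2K$ is uniformly within $u$ of an average of $k$ elements of $\CF'$.
There are at most $(5|\CF|)^k$ such averages, and we multiply them by
$2K$ to obtain the centers.
\end{proof}

\begin{corollary}
\label{cor:sample}
Let $\nu$ be any probability measure on $Z$. Let $x_1,\dots,x_k$ be
independent points with law $\nu$, where
$k\geq\delta^{-C}(\log N)^{d-1}$. With probability at least $1-1/N$,
$$
 \Bigl|\frac1k\sum_{j=1}^kg(x_j)-\int g\,d\nu\Bigr|\leq\delta
 \quad\text{for all }g\in B(d).
$$
\end{corollary}

\begin{proof}
By Theorem~\ref{th:main}, every $g\in B(d)$ is within $\delta/4$ of
$K\co(\CF)$, where $K\leq\delta^{-C}$. It thus suffices to have the
estimate, with $u=\delta/2K$ in place of $\delta$, for each $\psi\in\CF$.
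By~\eqref{eq:hoeffding}, this fails with probability at most
$4|\CF|e^{-ku^2/4}$, which is at most $1/N$ for $k$ as in the statement.
\end{proof}

\begin{corollary}
\label{cor:shatter}
Let $S\subset Z$ and $K\geq1$. Assume that every function
$S\to\{0,1\}$ extends to a function $g$ on $Z$ with
$\norm g_{A(d)}\leq K$. Then $|S|\leq(2K)^C(\log N)^{d-1}$.
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:sample} with $\delta=1/4K$ and with $\nu$ uniform
on $S$. We obtain $k\leq(2K)^C(\log N)^{d-1}$ points of $S$ that integrate
every $g$ with $\norm g_{A(d)}\leq K$ to within $1/4$. Take $g$ equal to
$0$ at these points and to $1$ on the rest of $S$. Then
$1-k/|S|\leq1/4$, and so $|S|\leq2k$.
\end{proof}

\subsection{Consequences for the Gowers norms}

\begin{corollary}
\label{cor:gowers}
\begin{enumerate}
\item There is a family $\CF$ of at most
$\exp(\delta^{-C}(\log N)^{d-1})$ functions bounded by $1$ such that,
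whenever $|f|\leq1$,
$$
 \norm f_{U(d)}^{2^d}-\delta\leq
 \max_{\psi\in\CF}|\langle f;\psi\rangle|\leq\norm f_{U(d)}.
$$
\item The set of functions bounded by $1$ can be covered by
$\exp(\delta^{-C}(\log N)^{d-1})$ balls of radius $\delta$ for the norm
$U(d)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part~(1) follows from Proposition~\ref{prop:net} and
Lemma~\ref{lem:pinned}.

For~(2), we use the energy argument of~\cite{TTV}. Take $\CF$ as in~(1),
with accuracy $\gamma=\frac12(\delta/2)^{2^d}$. Let $\Pi$ be the nearest
point projection of $\C$ onto the unit disc. Given $f$ with $|f|\leq1$,
start from $h=0$. As long as
$\re\theta\langle f-h;\psi\rangle>\gamma$ for some $\psi\in\CF$ and some
$\theta$ with $\theta^4=1$, replace $h$ by
$\Pi(h+\gamma\overline{\theta\psi})$. Each step decreases
$\norm{f-h}_2^2$ by at least $\gamma^2$, and so there are at most
$(5|\CF|)^{\gamma^{-2}}$ possible final functions $h$. At the end, all
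correlations of $(f-h)/2$ with $\CF$ are at most $\gamma$ in modulus.
By~(1), $\norm{(f-h)/2}_{U(d)}^{2^d}\leq2\gamma$, that is,
$\norm{f-h}_{U(d)}\leq\delta$.
\end{proof}

\subsection{Optimality}
\label{subsec:sharp}
For small fixed $\delta$, all of the powers of $\log N$ above are
attained on $Z=\F_2^n$. If $P$ is a polynomial of degree less than $d$,
then $(-1)^P$ is its own dual function, and so lies in $B(d)$.

Write $n=n_1+n_2$ with $n_1=\lfloor n/2\rfloor$. Let
$P\colon\F_2^{n_1}\to\F_2^{n_2}$ be a polynomial map of degree less than
$d$. The indicator function of its graph is
$$
 (x,y)\mapsto\E_{\lambda\in\F_2^{n_2}}(-1)^{\lambda\cdot(y-P(x))},
$$
which belongs to $B(d)$. For large $n$ there are at least $\exp(cn^d)$
such functions, at mutual uniform distance $1$. Thus the exponent in
Corollary~\ref{cor:cover} is optimal. The proof of that corollary gives
$\exp(O(K^2\log N\log(5|\CF|)))$ balls of radius $1/4$ from any family
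$\CF$ bounded by $1$ for which $K\co(\CF)$ approximates $B(d)$ to within
$1/8$. Hence the exponent in Theorem~\ref{th:main} is also optimal.

The polynomials of degree less than $d$ form a space of dimension
$D=\sum_{i<d}\binom ni$, and each nonzero one takes the value $1$ on a
proportion at least $2^{1-d}$ of $Z$. Any set of fewer than $D$ points
lies in the zero set of a nonzero $P$ in this space, and so integrates
$(-1)^P$ with error at least $2^{2-d}$. This shows that
Corollary~\ref{cor:sample} is optimal. For Corollary~\ref{cor:shatter},
take for $S$ the $D$ points of Hamming weight less than $d$, on which
every function to $\F_2$ extends to such a polynomial. Finally, if
$P\neq Q$, then
$$
 \norm{(-1)^P-(-1)^Q}_{U(d)}\geq
 \langle(-1)^P-(-1)^Q;(-1)^P\rangle\geq2^{2-d}.
$$
So part~(2) of Corollary~\ref{cor:gowers} is optimal, and with it
part~(1), from which it was deduced.

\subsection{The Inverse Theorem on random sets}
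\label{subsec:random}
The next statement is the only one in which we use the Inverse Theorem.

\begin{corollary}
There exist $\gamma,\kappa'>0$ and $C'$, depending only on $d$ and
$\delta$, with the following property. Let $x_1,\dots,x_k$ be independent
uniform points of $Z$, where $k\geq C'(\log N)^{d-1}$. With probability at
least $1-1/N$, every sequence $(c_j)$ with $|c_j|\leq1$ satisfies
$$
 \sup_{g\in B(d)}\Bigl|\frac1k\sum_jc_jg(x_j)\Bigr|\geq\delta
 \ \Longrightarrow\
 \sup_{\phi\in\CN(d,\gamma)}\Bigl|\frac1k\sum_jc_j\phi(x_j)\Bigr|
 \geq\kappa'.
$$
\end{corollary}

\begin{proof}
Choose $\CF$ and $K\leq\delta^{-C}$ such that $K\co(\CF)$ approximates
$B(d)$ to within $\delta/2$. Set $\gamma=\delta/8K$, and let
$\CN=\CN(d,\gamma)$ and $\kappa$ be given by the Inverse Theorem.

Let $\psi\in\CF$. If $\norm f_\infty=1$, then
$$
 |\langle f;\psi\rangle|\leq\norm f_{U(d)}
 \leq\gamma+\kappa^{-1}\sup_{\phi\in\CN}|\langle f;\phi\rangle|,
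$$
as we see by considering the cases $\norm f_{U(d)}<\gamma$ and
$\gamma\leq\norm f_{U(d)}\leq1$. By the Hahn-Banach Theorem, as in the
dual form of the Inverse Theorem in~\cite{HK}, we can write
$\psi=h_\psi+r_\psi$ with $h_\psi$ in the closure of $\kappa^{-1}\co(\CN)$
and $\norm{r_\psi}_1\leq\gamma$. Fix one such decomposition for each
$\psi$. Since $|r_\psi|\leq1+\kappa^{-1}$, Inequality~\eqref{eq:hoeffding}
shows that, for $C'$ large enough and with probability at least $1-1/N$,
$$
 \frac1k\sum_j|r_\psi(x_j)|\leq2\gamma\quad\text{for all }\psi\in\CF.
$$
Assume that this holds and that $(c_j)$ satisfies the hypothesis. Then
$(c_j)$ has correlation at least $\delta/2K=4\gamma$ with some
$\psi\in\CF$, and hence at least $2\gamma$ with $h_\psi$. We can take
$\kappa'=2\kappa\gamma$.
\end{proof}

\section{Comparison with uniform almost periodicity}

\subsection{The question of Host and Kra}

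\begin{definition}[Tao~\cite{T}]
The norm $\uap^0$ of a constant function is its modulus, and that of any
other function is infinite. For $k\geq0$, $\norm f_{\uap^{k+1}}$ is the
infimum of the $K>0$ for which there is a representation
$$
 f(x+y)=K\,\E_{\omega\in\Omega}\,c_{y,\omega}(x)\,u_\omega(x)
 \qquad(x,y\in Z).
$$
Here $\Omega$ is a finite probability space, $|u_\omega|\leq1$, and
$\norm{c_{y,\omega}}_{\uap^k}\leq1$.
\end{definition}

A \emph{polynomial phase of degree at most $k$} is a function $\phi$ of
modulus $1$ that is sent to $1$ by any $k+1$ of the operations
$\phi\mapsto\phi(\cdot+y)\bar\phi$. By induction, such a function
satisfies $\norm\phi_{\uap^k}\leq1$.

The norms $A(2)$ and $\uap^1$ coincide, and it is asked
in~\cite[Section~4.2]{HK} whether $A(d)$ and $\uap^{d-1}$ coincide for all
$d$. The answer is negative in a strong sense.

\begin{theorem}
\label{th:uap}
For every $d\geq3$, there exist arbitrarily large finite abelian groups
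$Z$ and sets $E\subset Z$ such that
$$
 \norm{1_E}_{\uap^{d-1}}\leq1\quad\text{and}\quad
 \norm{1_E}_{A(d)}\geq c\,(\log N)^c.
$$
\end{theorem}

We show that the unit ball of $\uap^{d-1}$ realizes all patterns on a set
of size $c(\log N)^d$, which Corollary~\ref{cor:shatter} forbids for any
bounded subset of $A(d)$. The use of set systems with restricted
intersections for such a purpose comes from the codes of
Yekhanin~\cite{Y}. See also~\cite{BL,BrG}.

\subsection{An interpolation lemma}

\begin{lemma}
\label{lem:interp}
Let $d\geq3$. There exist a finite field $\F$, a nonzero $\rho\in\F$, and
a polynomial $Q\in\F[X]$ of degree at most $d-2$ such that
$$
 \rho^b=Q(b)\ \text{ for }b=1,2,4,\dots,2^{d-1},\qquad
 \rho^b\neq Q(b)\ \text{ for }b=2^d.
$$
\end{lemma}

For $d=3$, we can take $\F=\F_5$, $\rho=3$, and $Q=X+2$.

\begin{proof}
We first work over $\C$. For $0\leq j<d$, set
$\lambda_j=\prod_{i\neq j}(2^j-2^i)^{-1}$, where $i$ runs from $0$ to $d-1$.
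By Lagrange's formula, values $y_j$ at the points $2^j$ are interpolated
by a polynomial of degree at most $d-2$ if and only if
$\sum\lambda_jy_j=0$. Let
$$
 R(X)=\sum_{j=0}^{d-1}\lambda_jX^{2^j}.
$$
The product of the moduli of the nonzero roots of $R$ is
$$
 |\lambda_0/\lambda_{d-1}|=2^{(d-1)(d-2)/2}>1.
$$
Thus a root $\rho$ of maximal modulus has $|\rho|>1$, and
$R(\rho^2)\neq0$. Let $Q$ be the polynomial of degree at most $d-2$ with
$Q(2^j)=\rho^{2^j}$ for $0\leq j<d$. If this also held for $j=d$, then
$Q(2X)$ would take the value $(\rho^2)^{2^j}$ at $2^j$ for $0\leq j<d$.
We would have $R(\rho^2)=0$, a contradiction.

Consider the subring of $\C$ generated by $\rho$, $\rho^{-1}$, the
coefficients of $Q$, and the inverse of $\rho^{2^d}-Q(2^d)$. It is
finitely generated, and so its quotient by a maximal ideal is a finite
field. The images of $\rho$ and $Q$ have the required properties.
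\end{proof}

\subsection{Proof of Theorem~\ref{th:uap}}
Take $\F,\rho,Q$ as in Lemma~\ref{lem:interp}. Let $p$ be the
characteristic of $\F$ and let $M=p(|\F|-1)$, so that $\rho^b$ and $Q(b)$
are defined for $b\in\Z/M\Z$. Let $W=\F_2^m$ with $m\geq d$, let $n=2^m$,
and set
$$
 Z=(\Z/M\Z)^W,\qquad\log N=n\log M.
$$
Let $\CU$ be the set of $d$-dimensional subspaces of $W$. Counting graphs
of linear maps gives $|\CU|\geq2^{d(m-d)}=2^{-d^2}n^d$. For $U\in\CU$ and
$J\subset\CU$, define
$$
 b_U(x)=\sum_{w\in U}x_w,\qquad
 E_J=\bigl\{x\in Z\colon\rho^{b_U(x)}=Q(b_U(x))
 \text{ for all }U\in J\bigr\}.
$$

\medskip\noindent\textbf{a) The sets $E_J$ are almost periodic.}
We have $x+y\in E_J$ if and only if
$$
 \rho^{b_U(x)}=\rho^{-b_U(y)}Q\bigl(b_U(x)+b_U(y)\bigr)
 \quad\text{for all }U\in J.
$$
Let $\omega=(\chi_U)_{U\in J}$ be a family of independent uniform additive
characters of $\F$. By orthogonality,
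$1_{E_J}(x+y)=\E_\omega c_{y,\omega}(x)u_\omega(x)$, where
\begin{align*}
 u_\omega(x)&=\prod_{U\in J}\chi_U\bigl(\rho^{b_U(x)}\bigr),\\
 c_{y,\omega}(x)&=\prod_{U\in J}\overline{\chi_U}
 \Bigl(\rho^{-b_U(y)}Q\bigl(b_U(x)+b_U(y)\bigr)\Bigr).
\end{align*}
Since $b_U$ is a homomorphism, each $c_{y,\omega}$ is a polynomial phase of
degree at most $d-2$. Therefore $\norm{1_{E_J}}_{\uap^{d-1}}\leq1$.

\medskip\noindent\textbf{b) They realize all patterns on a large set.}
For $U\in\CU$, let $x^U\in Z$ be the indicator vector of $U$. Then
$b_{U'}(x^U)=|U\cap U'|$. This equals $2^d$ if $U'=U$, and belongs to
$\{1,2,\dots,2^{d-1}\}$ otherwise. By Lemma~\ref{lem:interp},
$$
 x^U\in E_J\quad\text{if and only if}\quad U\notin J.
$$
Thus the functions $1_{E_J}$ restrict to all the $\{0,1\}$-valued functions
on $S=\{x^U\colon U\in\CU\}$.

Let $K=\max_J\norm{1_{E_J}}_{A(d)}$, and note that $K\geq1$. By
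Corollary~\ref{cor:shatter},
$$
 2^{-d^2}n^d\leq|S|\leq(2K)^C(n\log M)^{d-1}.
$$
As $M$ depends only on $d$, we conclude that $K\geq c(\log N)^c$. \qed

\section{Further directions}

Theorem~\ref{th:main} counts the functions needed for uniform
approximation, but does not describe them algebraically. The count is
consistent with the following strengthening of the Inverse Theorem,
which we have not proved.

\begin{question}
Is every function in $B(d)$ within uniform distance $\delta$ of a
combination of nilsequences of degree $d-1$, where the complexity and the
sum of the moduli of the coefficients are bounded in terms of $d$ and
$\delta$ alone?
\end{question}

The examples in Section~\ref{subsec:sharp} live on groups of large rank.
For cyclic groups, we do not know whether $(\log N)^{d-1}$ can be replaced
by $\log N$ in Theorem~\ref{th:main}. It would also be interesting to find
the true dependence on $\delta$. Our induction gives an exponent $C$ that
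grows rapidly with $d$, whereas square root cancellation in
Corollary~\ref{cor:sample} would correspond to $C=2$.

\appendix
\section{Proof of the lemma on matrix coefficients}
\label{app:matrix}

The argument is the method of matrix multiplicative
weights~\cite{TRW,AK}, used as in~\cite{ACHKN}. We need the
Golden-Thompson Inequality: $\tr e^{X+Y}\leq\tr(e^Xe^Y)$ for Hermitian
matrices $X$ and $Y$ (see~\cite[Section~IX.3]{Bh}).

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
Consider the Hilbert space $L^2(Z)\oplus L^2(Z)\oplus\C$, of dimension
$2N+1$, with inner product $(\cdot,\cdot)$. For $T\in\CT$ and $\theta^4=1$,
define the Hermitian contraction
$$
 H_{T,\theta}(f_1,f_2,z)=(\theta Tf_2,\ \bar\theta T^*f_1,\ 0).
$$
The set $\CK$ of these operators satisfies $\CK=-\CK$ and
$|\CK|\leq4|\CT|$. Given $(a,b)$, choose $z\geq0$ such that
$v=(\bar a/\sqrt2,\,b/\sqrt2,\,z)$ is a unit vector. Then
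\begin{equation}
\label{eq:coeff}
 (H_{T,\theta}v,v)=\re\bigl(\theta\langle a;Tb\rangle\bigr).
\end{equation}
For a Hermitian operator $X$, set
$$
 \rho_X=e^X/\tr e^X,\qquad\Phi(X)=\log\tr e^X-(Xv,v).
$$
We have $\Phi(0)=\log(2N+1)\leq3\log N$. Also $\Phi(X)\geq0$, because
$(Xv,v)$ is at most the largest eigenvalue of $X$.

Let $\lambda=\gamma/6$ and start from $X=0$. As long as some $H\in\CK$
satisfies
$$
 (Hv,v)-\tr(\rho_XH)>2\lambda,
$$
replace $X$ by $X+\lambda H$, using the first such $H$ in a fixed ordering
of $\CK$. Since $e^{\lambda H}\leq(1+\lambda^2)I+\lambda H$, the
Golden-Thompson Inequality gives
$$
 \tr e^{X+\lambda H}\leq
 \bigl(1+\lambda^2+\lambda\tr(\rho_XH)\bigr)\tr e^X .
$$
Consequently
$$
 \Phi(X+\lambda H)\leq
 \Phi(X)+\lambda^2+\lambda\tr(\rho_XH)-\lambda(Hv,v)
 <\Phi(X)-\lambda^2 .
$$
The process thus stops after at most $J=108\gamma^{-2}\log N$ steps, and
the final operator $X$ takes at most $(4|\CT|+1)^J\leq(5|\CT|)^J$ values.

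Place two pairs in the same class when they lead to the same final $X$.
Since $\CK=-\CK$, for each of them
$$
 |(Hv,v)-\tr(\rho_XH)|\leq\gamma/3\quad\text{for all }H\in\CK.
$$
By~\eqref{eq:coeff}, the real and imaginary parts of
$\langle a;Tb\rangle-\langle a';Tb'\rangle$ are at most $2\gamma/3$ in
absolute value. Its modulus is therefore at most
$2\sqrt2\,\gamma/3<\gamma$.
\end{proof}

\end{document}
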